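\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumerate,lmodern}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dF}{\mathbb{F}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[On the spectrum of iterated random lifts]{On the spectrum of iterated
random lifts: the Ramanujan bound along a random tower}
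\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take a finite graph, then a random double cover of it, then a random double
cover of the result, and so on. We prove that almost surely the eigenvalues
created at all high levels of this tower exceed the spectral radius of the
universal cover by at most a negative power of the number of vertices. In
particular, random towers of regular graphs are asymptotically Ramanujan. We
also show that the actions of random automorphisms of a rooted tree on its
levels converge strongly to the regular representation of the free group.
Both results hold for lifts by any transitive permutation group. The proof is
a second moment computation for non-backtracking paths that are stopped after
a bounded number of self-intersections.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a transitive group of permutations of $[m]=\{1,\dots,m\}$, where
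$m\geq2$. A \emph{random $Q$-lift} of a graph $G=(V,E)$ has vertex set
$V\times[m]$. For each edge $e$ of $G$, say from $x$ to $y$, one draws an
independent uniform element $\sigma_e\in Q$, and joins $(x,i)$ to
$(y,\sigma_e(i))$ for every $i\in[m]$. Loops and multiple edges are allowed.
Fix a finite connected graph $G_0$ with more edges than vertices. The
\emph{random tower} over $G_0$ is the sequence
\begin{equation}\label{tower}
  G_0\longleftarrow G_1\longleftarrow G_2\longleftarrow\cdots
\end{equation}
in which $G_{n+1}$ is a random $Q$-lift of $G_n$. The graph $G_n$ has
$N_n=N_0m^n$ vertices. The basic example is $m=2$, the iterated random
$2$-lifts.

The adjacency matrix of $G_n$ preserves the space of functions whose sum
vanishes on each fiber over $G_{n-1}$. Its eigenvalues on this space are
called \emph{new}, and the remaining ones are those of $G_{n-1}$. We set
\begin{equation}\label{lambda}
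  \lambda_n:=\max\big\{|\lambda|:\ \lambda\text{ is a new eigenvalue of }G_n\big\}.
\end{equation}
Let $T$ be the universal covering tree of $G_0$, and let $\rho$ be the norm of
its adjacency operator. When $G_0$ is $d$-regular, $\rho=2\sqrt{d-1}$ is the
Ramanujan bound.

The spectrum of a single uniform lift of large degree, the model of Amit and
Linial \cite{AL}, is well understood. Friedman \cite{Fr08} proved Alon's
conjecture that random regular graphs are nearly Ramanujan; see also Bordenave
\cite{Bo}. Bordenave and Collins \cite{BC} showed that the new eigenvalues of a
large uniform lift of any base graph are bounded by $\rho+o(1)$, as conjectured
in \cite{Fr03}. Polynomially small error terms were obtained in
\cite{HY,CGTV}.

Less is known about towers. Bilu and Linial \cite{BL} proposed to build optimal
expanders by repeated $2$-lifts. Marcus, Spielman and Srivastava \cite{MSS}
did this for bipartite graphs, with lifts that are carefully selected. For a
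random $2$-lift of a regular expander, the new eigenvalues are at most a
constant multiple of the largest nontrivial old one \cite{ACKM}, a bound that
deteriorates under iteration. Mohanty, O'Donnell and Paredes \cite{MOP}
obtained the bound $2\sqrt{d-1}+o(1)$ for one random $2$-lift of a $d$-regular
graph on $N$ vertices in which every ball of radius $R\gg(\log\log N)^2$ has
at most one cycle. O'Donnell and Wu \cite{OW} extended this to matrix
polynomials. The constructions in these two papers start from a large graph
and perform a limited number of lifts. For the infinite tower \eqref{tower},
with $m=2$ and $G_0$ a bouquet of loops, Glasner \cite{Gl} proved that almost
surely the number of components stays bounded and that the components are
expanders. The counterpart of the Alon and Friedman conjectures for this model
has, to our knowledge, remained open.

\begin{question}\label{question}
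Does $\lambda_n$ converge to $\rho$ almost surely?
\end{question}

A tower is much more rigid than a uniform lift of the same size. When $m=2$,
it uses only $O(N_n)$ random bits and its monodromy group is nilpotent. It
also never forgets: an exceptional eigenvalue created at a low level is
present at all later ones. So the most one can hope for is that such accidents
die out. We show that they do, at a rate that is exponential in the level.

\begin{theorem}\label{th:tower}
There is $c=c(G_0,m)>0$ such that almost surely, for all $n$ large enough,
\begin{equation}\label{rate}
  \lambda_n\leq\rho+N_n^{-c}.
\end{equation}
Moreover, $\lambda_n\to\rho$ almost surely.
\end{theorem}

The convergence is not specific to the adjacency matrix. Let $W$ be the
infinite iterated wreath product of $Q$, a compact group of automorphisms of
the rooted $m$-ary tree. For $m=2$ it is the full automorphism group. Choose
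$k\geq2$ independent Haar elements of $W$, as in Ab\'ert and Vir\'ag
\cite{AV}. They define an action of the free group $\dF_k$ on the tree, and the
Schreier graphs of the levels form the random tower over a bouquet of $k$
loops. Let $\pi_n$ be the representation of $\dF_k$ on the functions on level
$n$ whose sum vanishes over the children of each vertex of level $n-1$. Write
$\reg$ for the regular representation on $\ell^2(\dF_k)$.

\begin{theorem}\label{th:strong}
Almost surely, for every $D\geq1$ and every $p\in M_D(\dC)\otimes\dC[\dF_k]$,
\begin{equation}\label{strong}
  \lim_{n\to\infty}\|\pi_n(p)\|=\|\reg(p)\|.
\end{equation}
\end{theorem}

This is strong convergence in the sense of \cite{BC}. Here it holds for one
tuple, drawn once from a fixed compact group, and for $m=2$ all the
representations factor through finite $2$-groups. The representation of
$\dF_k$ on $L^2$ of the boundary of the tree is the sum of the constants and
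of the $\pi_n$. Hence, modulo compact operators, it generates the reduced
$C^*$-algebra of $\dF_k$. Glasner \cite{Gl} also considered the towers obtained
by substituting the random automorphisms into words $v_1,\dots,v_l$. If the
words form a basis of the subgroup they generate, then \eqref{strong} with
$p=\sum_i(v_i+v_i^{-1})$ gives the optimal bound $2\sqrt{2l-1}+o(1)$ for the
new eigenvalues of these towers, for all such words simultaneously.

We derive \eqref{rate} from a non-asymptotic estimate for one lift of a
deterministic graph. A graph is \emph{$R$-tangle-free} if each of its balls of
radius $R$ contains at most one cycle. A \emph{centered connection} of
dimension $s$ is a family of random unitary $s\times s$ matrices $u_e$, indexed
by the oriented edges, such that $\dE[u_e]=0$, reversing $e$ inverts $u_e$, and
the matrices on distinct unoriented edges are independent. If $e^-$ and $e^+$
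denote the origin and the end of $e$, the twisted adjacency matrix acts on
functions $f:V\to\dC^s$ by
\begin{equation}\label{twisted}
  (A_uf)(x)=\sum_{e:\,e^-=x}u_ef(e^+).
\end{equation}
The new eigenvalues of a random $Q$-lift are the eigenvalues of $A_u$, where
$u_e$ is the map $\varphi\mapsto\varphi\circ\sigma_e$ on the functions of sum
zero on $[m]$. This connection has dimension $m-1$, and it is centered because
$Q$ is transitive.

\begin{theorem}\label{th:step}
For every $\delta>0$ there are $c,C>0$, depending only on $T$ and $\delta$,
with the following property. Let $G$ be a graph on $N$ vertices whose
components all have universal cover $T$, and suppose that $G$ is
$R$-tangle-free for an integer $R\geq\delta\log N$. Then, for every centered
connection $u$ of dimension $s$,
\begin{equation}\label{step}
  \dP\big(\|A_u\|\geq\rho+N^{-c}\big)\leq\frac{Cs}{N^3}.
\end{equation}
\end{theorem}

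In this regime the error term of \cite{MOP}, which concerns random signs on
regular graphs, is a negative power of $\log N$. Theorem \ref{th:step} also
controls all the levels of a tower at once when the base is well chosen.

\begin{corollary}\label{seed}
For $d\geq3$ and $\delta>0$ there are $c,C>0$, depending only on $d,m,\delta$,
such that the following holds. If $G_0$ is $d$-regular and $R$-tangle-free
with $R\geq\delta\log N_0$, then with probability at least $1-C/N_0$,
\[
  \lambda_{n+1}\leq2\sqrt{d-1}+N_n^{-c}\quad\text{for every }n\geq0.
\]
\end{corollary}

For instance, uniformly random $2$-lifts of a large Ramanujan graph of
Lubotzky, Phillips and Sarnak \cite{LPS} are likely to stay within $N_0^{-c}$
of the Ramanujan bound forever. Our exponent $c$ is small and we have not tried
to optimize it. We do not claim a rate in \eqref{strong}.

\subsection{Overview of the proof}

The first step is to show that lifting creates the geometry needed in Theorem
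\ref{th:step}: the graph $G_n$ is $R$-tangle-free with $R$ proportional to
$n$. A small subgraph of $G_n$ with two cycles projects to a subgraph with two
cycles at each lower level. The size of the projection can change only a few
times, and each level where it does not change costs a factor $m^{-2}$ in
probability. This outweighs the growth of the graph by a factor $m$. For $m=2$
and regular $G_0$, this step and the theorem of \cite{MOP} already answer
Question \ref{question}, without the rate \eqref{rate}.

The second step is the proof of \eqref{step}. A trace method would require
paths of length $N^{c}$, whose self-intersections are hard to control in a
deterministic graph. We avoid this by stopping the paths. To see how, suppose
that $G$ is $(q+1)$-regular with girth larger than $2R$, and that the $u_e$
are uniform signs. Let $A_uf=zf$ with $z>2\sqrt q$, and write $z=w^{-1}+qw$
with $0<w<q^{-1/2}$. The function $\psi(e)=u_ef(e^+)-wf(e^-)$ satisfies
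\begin{equation}\label{toy}
  \psi(e)=wu_e\sum_{e'}\psi(e'),
\end{equation}
where $e'$ runs over the non-backtracking continuations of $e$. Substitute
\eqref{toy} into itself, and stop expanding a path when it first returns to a
vertex that it has visited. Let $L_{e,e'}$ be the sum of the signed weights of
the stopped paths with first edge $e$ and last edge $e'$. The existence of a
nonzero solution $\psi$ forces $\|L\|_{\HS}\geq1/q$, where $\|\cdot\|_{\HS}$ is
the Hilbert--Schmidt norm.

A stopped path uses each of its edges once, and distinct terms of $L_{e,e'}$
are orthogonal. There are at most $2Ntq^{t-R}$ stopped paths of length $t$,
because the last $R$ steps are determined by the earlier vertex at which they
end. Therefore
\begin{equation}\label{toy2}
  \dE\|L\|_{\HS}^2\leq\sum_{t\geq1}2Ntq^{t-R}w^{2t}
  \leq\frac{2Nq^{-R}}{(1-qw^2)^2}.
\end{equation}
So one self-intersection gains the factor $q^{-R}$, and it costs only a fixed
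power of $1/(z-2\sqrt q)$. This gain is not enough, since $q^R\leq N$. But if
$R\geq\delta\log N$, a bounded number of such gains beats the factor $N$. We
therefore stop a path when it has closed $K$ cycles, where $K$ is a large
constant. The paths can be arbitrarily long, but their topology is bounded.

Several ingredients come from earlier work. Tangles and their use with
non-backtracking paths are due to Friedman \cite{Fr08} and Bordenave
\cite{Bo}. Conditioning on a good event that leaves the signs independent, and
then summing over pairs of paths in which every edge is repeated, is the
scheme of \cite{BCCT} for the spectral radius of matrices with independent
entries, and of \cite{MOP} for signed graphs. The general form of \eqref{toy},
with weights given by the Green function of the tree, goes back to
\cite{An,BC}. Expansions that are stopped after repeated visits appear in the
study of quantum diffusion \cite{ESY}.

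Section \ref{counting} contains the combinatorial estimates and the first
step. Section \ref{statistics} proves the general form of \eqref{toy2}. The
theorems are deduced in Section \ref{proofs}.

\section{Counting paths and tangles}\label{counting}

\subsection{Paths, rank and tangles}

Every edge of a graph has two orientations $e$ and $\bar e$, which are distinct
even for a loop. The degree of $x$ is the number of oriented edges with origin
$x$. A \emph{path} of length $|\gamma|=t\geq0$ from $x$ is a sequence
$\gamma=(e_1,\dots,e_t)$ of consecutive oriented edges starting at $x$, and
$\bar\gamma$ denotes its reversal. We write $e\to e'$ if $e'$ starts at $e^+$
and $e'\neq\bar e$. The path is \emph{non-backtracking} if $e_i\to e_{i+1}$ for
all $i<t$. Its \emph{support} $[\gamma]$ is the subgraph formed by the vertices
and the unoriented edges that it visits.

The \emph{rank} of a finite connected graph $F$ is $\rk F=|E(F)|-|V(F)|+1$.
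The ball $B(x,R)$ is the union of the supports of the paths of length at most
$R$ from $x$. Thus a graph is $R$-tangle-free if $\rk B(x,R)\leq1$ for every
$x$. If $F$ is a finite connected subgraph of a cover of $G$, and $F'$ is its
image in $G$, then
\begin{equation}\label{descend}
  \rk F\geq r\quad\Longrightarrow\quad\rk F'\geq r,\qquad r=1,2.
\end{equation}
Indeed, the map $F\to F'$ is locally injective, hence injective on fundamental
groups, and a subgroup of a trivial or cyclic group is trivial or cyclic,
respectively. In particular, covers of $R$-tangle-free graphs are
$R$-tangle-free.

Suppose that $B(x,R)$ has rank one. Deleting the edges of its cycle leaves a
forest, each component of which contains exactly one vertex of the cycle. We
denote by $\theta_x$ the unique simple path in this forest from $x$ to the
cycle.

\begin{lemma}[Short paths]\label{short}
In an $R$-tangle-free graph, two given vertices are joined by at most two
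non-backtracking paths of a given length $t\leq R$.
\end{lemma}

\begin{proof}
The paths from $x$ to $y$ lie in $B(x,R)$, and we may assume that this ball has
rank one. Its universal cover is a line with finite trees attached, and the
deck group acts by translations. Fix a lift $\tilde x$ of $x$. The paths to be
counted correspond to the lifts of $y$ at distance $t$ from $\tilde x$. The
lifts $y_i$ of $y$ are at the same distance $d_y$ from the line, and they have
distinct projections $p_i$ on it. Let $d_x$ and $p$ be the corresponding data
for $\tilde x$. The distance from $\tilde x$ to $y_i$ equals $d_x+|p_i-p|+d_y$
if $p_i\neq p$, and is at most $d_x+d_y$ if $p_i=p$. Each value is therefore
taken at most twice.
\end{proof}

\subsection{Tangles in a random tower}

Let $\Delta$ be the maximal degree of $G_0$. Note that the vertex set
$V_0\times[m]^n$ of $G_n$ is not random.

\begin{lemma}[Disappearance of tangles]\label{tangles}
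\leavevmode
\begin{enumerate}[1)]
\item Let $\gamma$ be a path of length $t\leq n$ in $G_0$, let $x$ be a vertex
of $G_n$ above its origin, and let $F_n$ be the support of the lift of $\gamma$
to $G_n$ that starts at $x$. Then, for $r=1,2$,
\[
  \dP(\rk F_n\geq r)\leq\binom ntm^{-r(n-t)}.
\]
\item There is $\delta_0=\delta_0(\Delta,m)>0$ such that, for every $n$, the
graph $G_n$ is $\lfloor\delta_0n\rfloor$-tangle-free with probability at least
$1-N_0m^{-n/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_j$ be the image of $F_n$ in $G_j$. It is the support of the lift of
$\gamma$ that starts at the image of $x$, so it is determined by $G_j$. Consider
the events
\[
  E_j=\big\{\rk F_j\geq r,\ |V(F_{j+1})|=|V(F_j)|\big\},\qquad0\leq j<n.
\]
On $E_j$, each vertex $v$ of $F_j$ has exactly one preimage $(v,i_v)$ in
$F_{j+1}$, and $\sigma_e(i_{e^-})=i_{e^+}$ for every edge $e$ of $F_j$. The
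label $i_v$ of the starting vertex is prescribed by $x$, so the permutations on
a spanning tree of $F_j$ determine all the labels. At least $r$ edges remain.
As $Q$ is transitive, each of them satisfies its constraint with probability
$1/m$, independently of the others. Hence
$\dP(E_j\mid G_0,\dots,G_j)\leq m^{-r}$.

The sequence $|V(F_j)|$ is nondecreasing, with values in $\{1,\dots,t+1\}$. If
$\rk F_n\geq r$, then by \eqref{descend} at least $n-t$ of the events $E_j$
occur. A union bound over their indices proves the first assertion.

Now suppose that $\rk B(x,R)\geq2$ in $G_n$. Take a breadth-first spanning tree
of the ball and two edges outside it. Each of these edges, completed by paths
of the tree, gives a closed path from $x$ of length at most $2R$. So some path
of length $t=4R$ from $x$ has a support of rank at least two. If
$1\leq R\leq\delta_0n$ and $\delta_0\leq1/4$, the probability that such a
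vertex $x$ and such a path exist is at most
\[
  N_0m^n\Delta^t\binom ntm^{-2(n-t)}
  \leq N_0m^{-n}\Big(\frac{\mathrm e\Delta m^2n}{t}\Big)^t
  \leq N_0m^{-n}\Big(\frac{\mathrm e\Delta m^2}{4\delta_0}\Big)^{4\delta_0n}.
\]
This is at most $N_0m^{-n/2}$ if $\delta_0$ is small enough. The case $R=0$ is
trivial.
\end{proof}

\subsection{Arcs and skeletons}

Let $J$ be a finite connected graph, and let $P$ be a nonempty set of vertices
of $J$ that contains all those of degree different from two. An \emph{arc} of
$(J,P)$ is a non-backtracking path in $J$ of positive length, with both ends in
$P$ and no interior vertex in $P$. We identify an arc with its reversal unless
an orientation is specified. An arc has no repeated edge, and the arcs
partition the edges of $J$. The \emph{skeleton} is the graph whose vertex set
is $P$ and whose edges are the arcs. It is connected and has the same rank as
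$J$, so
\begin{equation}\label{arcs}
  \text{the number of arcs is }\rk J+|P|-1.
\end{equation}

Suppose that $J$ is the support of a non-backtracking path of positive length,
and that $\rk J\leq K$. Only the two ends of the path can have degree one in
$J$. Since $\sum_v(\deg_Jv-2)=2\rk J-2$, it follows that
\begin{equation}\label{branch}
  J\text{ has at most }2K\text{ vertices of degree at least three.}
\end{equation}

\subsection{Counting}

In this subsection $G$ is an $R$-tangle-free graph, with $R\geq1$. The first
estimate says that a path has little freedom inside a support of bounded rank.

\begin{lemma}[Paths in a support]\label{inside}
Let $J$ be the support of a non-backtracking path in $G$, with $\rk J\leq K$
and $K\geq2$. Let $\beta>0$ satisfy $16K(R+1)\leq\mathrm e^{\beta R/2}$. Then
the number of non-backtracking paths of length $t$ in $J$ from a given vertex
is at most $16K(t+1)\mathrm e^{\beta t/2}$.
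\end{lemma}

\begin{proof}
We may assume that $J$ has an edge. Let $P$ consist of the given vertex $v$,
the ends of the path, and the vertices of degree at least three. By
\eqref{arcs} and \eqref{branch} there are at most $3K+2\leq4K$ arcs. A vertex
within distance $t$ of $v$ in $J$ lies on some arc, within $t$ steps of one of
its ends. There are at most $8K(t+1)$ such vertices. For $t\leq R$, Lemma
\ref{short} then bounds the number of paths by $16K(t+1)$. A longer path is cut
into $\lfloor t/R\rfloor$ pieces of length $R$ and one shorter piece, and each
piece of length $R$ can be chosen in at most $\mathrm e^{\beta R/2}$ ways.
\end{proof}

The second estimate locates the gains described in the overview. Some care is
needed, because many cycles may be closed by short arcs. Let $j\geq8$ be an
even integer, assume that $R\geq8j^3$, and put
\begin{equation}\label{param}
  K=j^4,\qquad h=j^3,\qquad\ell=\Big\lfloor\frac R{8h}\Big\rfloor\geq\frac R{16h}.
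\end{equation}
An \emph{exploration} from a vertex $x$ is a sequence of non-backtracking paths
$\alpha_1,\alpha_2,\dots$, each of which starts at $x$ or at the end of an
earlier one. We call $\alpha_i$ \emph{rigid} if $|\alpha_i|\geq\ell$ and one of
the following holds:
\begin{enumerate}[(a)]
\item $\alpha_i$ ends at $x$ or at the end of one of
$\alpha_1,\dots,\alpha_{i-1}$;
\item if $v$ is the vertex of $\alpha_i$ located $\ell$ steps before its end,
then $B(v,R)$ has rank one, and the last $\ell$ steps of $\alpha_i$ are the
first $\ell$ steps of $\theta_v$.
\end{enumerate}

\begin{lemma}[Rigid arcs]\label{rigid}
Let $(J,P)$ be as above, with $J\subset G$, $\rk J=K$ and $|P|\leq5K$, and let
$x\in P$. The arcs of $(J,P)$ can be ordered and oriented to form an
exploration from $x$ in which at least $K/2$ of them are rigid.
\end{lemma}

\begin{proof}
Call an arc \emph{short} if its length is less than $\ell$, and \emph{long}
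otherwise. Delete the long arcs from the skeleton, and call the resulting
components \emph{clusters}. Distances in a cluster are measured in numbers of
arcs. A cluster is \emph{small} if it has at most $h$ vertices, and
\emph{large} otherwise. Viewed as a subgraph of $G$, a small cluster lies in a
ball of radius $h\ell\leq R$, so its rank is at most one.

Next we bound the total rank of the large clusters. In their union, choose a
maximal set of vertices at mutual distances greater than $2h$, and let $\nu$ be
its size. The balls of radius $h$ around these vertices are disjoint, and each
has more than $h$ vertices. Hence $\nu\leq5K/h=5j$. By maximality, a
breadth-first search from the chosen vertices gives a spanning forest of the
large clusters, made of $\nu$ rooted trees of depth at most $2h$.

Suppose that two of these trees are joined by three short arcs, or that two
short arcs outside the forest have all their ends in the same tree. Then we
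obtain a connected subgraph of $G$ of rank two, contained in a ball of radius
$(6h+2)\ell\leq R$. This is impossible. So at most $\nu+2\binom\nu2=\nu^2$ arcs
of the large clusters lie outside the forest, and the total rank of the large
clusters is at most $25j^2$.

Take a spanning tree of the skeleton that contains a spanning tree of each
cluster. List its arcs first, oriented away from $x$ and in order of increasing
depth. Then list the $K$ remaining arcs in any way. This is an exploration from
$x$. The number of short arcs outside the tree is the total rank of the
clusters. Let $n_1$ be the number of long arcs outside the tree, and $n_2$ the
number of small clusters of rank one. We have shown that
\[
  n_1+n_2\geq K-25j^2.
\]
The $n_1$ long arcs outside the tree satisfy (a).

Finally, let $Z$ be a small cluster of rank one that does not contain $x$.
Exactly one oriented arc $\alpha$ of the tree enters $Z$, and it is long. Let
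$v$ be the vertex located $\ell$ steps before its end. As $(h+1)\ell\leq R$,
the ball $B(v,R)$ contains $Z$, so the cycle of $Z$ is the unique cycle of this
ball. Follow the last $\ell$ steps of $\alpha$, and then a shortest path in $Z$
to the cycle. The resulting path repeats no edge and uses no edge of the cycle,
so it is $\theta_v$. Hence $\alpha$ satisfies (b). Distinct clusters give
distinct arcs, and the number of rigid arcs is at least $K-25j^2-1\geq K/2$.
\end{proof}

\section{Statistics of stopped paths}\label{statistics}

Let $G$ be a graph with $N$ vertices and degrees at most $\Delta$, which is
$R$-tangle-free with $R\geq\delta\log N$. Let $u$ be a centered connection of
dimension $s$ on $G$. Each oriented edge $e$ also carries a deterministic
weight $w_e\in M_D(\dC)$. For a path $\gamma=(e_1,\dots,e_t)$ we put
\[
  w(\gamma)=w_{e_1}\cdots w_{e_t},\qquad u(\gamma)=u_{e_1}\cdots u_{e_t},\qquad
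  \omega(\gamma)=\max\big(\|w(\gamma)\|,\|w(\bar\gamma)\|\big).
\]
The function $\omega$ is submultiplicative under concatenation, invariant under
reversal, and equal to one on paths of length zero. From now on all paths in
sums are non-backtracking. We assume that, for some $M,A\geq1$ and $\beta>0$,
\begin{align}
  \sum_{\gamma\text{ from }x}\omega(\gamma)^2&\leq M
  &&\text{for every vertex }x,\label{W1}\\
  \omega(\gamma)&\leq A\mathrm e^{-\beta|\gamma|}
  &&\text{for every non-backtracking path }\gamma.\label{W2}
\end{align}
In the proof of Theorem \ref{th:step}, $A$ and $\beta$ will be fixed, while $M$
will be a small power of $N$.

Fix an even integer $j\geq\max(8,80/(\beta\delta))$, and define $K$ and $\ell$
by \eqref{param}. Throughout this section we assume that $N$ is large enough,
in terms of $\beta$ and $\delta$ only, to ensure $R\geq8j^3$ and
$16K(R+1)\leq\mathrm e^{\beta R/2}$. The choice of $j$ gives
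\begin{equation}\label{gain}
  \beta\ell K\geq\frac{\beta Rj}{16}\geq5\log N.
\end{equation}

A non-backtracking path is \emph{stopped} if its support has rank $K$, and the
support of each proper initial segment has smaller rank. Define a block matrix
$L$, indexed by the oriented edges of $G$, by
\begin{equation}\label{defL}
  L_{e,e'}=\sum_{\gamma=(e,\dots,e')\text{ stopped}}w(\gamma)\otimes u(\gamma).
\end{equation}
The graph $G$ has finitely many subgraphs. So Lemma \ref{inside} and
\eqref{W2} give
\begin{equation}\label{tail}
  \sum_{|\gamma|=t,\ \rk[\gamma]\leq K}\omega(\gamma)
  \leq C(G,K)\,A\,(t+1)\mathrm e^{-\beta t/2}.
\end{equation}
In particular the series \eqref{defL} converges absolutely, uniformly over all
weights that satisfy \eqref{W2}.

\begin{lemma}[Stopping]\label{stopping}
Suppose that a nonzero function $\psi$ on the oriented edges, with values in
$\dC^D\otimes\dC^s$, satisfies
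\begin{equation}\label{fixed}
  \psi(e)=(w_e\otimes u_e)\sum_{e':\,e\to e'}\psi(e')\qquad\text{for every }e.
\end{equation}
Then $\|L\|_{\HS}\geq1/\Delta$.
\end{lemma}

\begin{proof}
Write $(S\psi)(e)=\sum_{e':\,e\to e'}\psi(e')$, so that $\|S\|\leq\Delta$. One
step of a path increases the rank of its support by at most one. By induction
on $t\geq1$, equation \eqref{fixed} gives
\[
  \psi(e)=\sum_{\gamma}\big(w(\gamma)\otimes u(\gamma)\big)(S\psi)(e_\gamma).
\]
Here $e_\gamma$ is the last edge of $\gamma$, and the sum runs over the paths
with first edge $e$ that either are stopped and have length at most $t$, or
have length $t$ and a support of rank less than $K$. By \eqref{tail}, the paths
of the second kind contribute $o(1)$ as $t\to\infty$. Hence $\psi=LS\psi$, and
$1\leq\Delta\|L\|\leq\Delta\|L\|_{\HS}$.
\end{proof}

\begin{proposition}[Main estimate]\label{main}
There is a constant $C=C(D,A,\beta,\delta)$ such that
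\[
  \dE\|L\|_{\HS}^2\leq Cs\,M^{12K}N^{-4}.
\]
\end{proposition}

\begin{proof}
Expanding the square, we get
\[
  \dE\|L\|_{\HS}^2=\sum_{\gamma,\gamma'}\Tr\big(w(\gamma)w(\gamma')^*\big)\,
  \dE\Tr\big(u(\gamma)u(\gamma')^*\big),
\]
where $\gamma$ and $\gamma'$ are stopped paths with the same first edge and the
same last edge. If some unoriented edge is traversed exactly once by the two
paths together, the expectation vanishes, since the connection is centered.
Call the other pairs \emph{matched}. Then
\begin{equation}\label{pairs}
  \dE\|L\|_{\HS}^2\leq Ds\sum_{(\gamma,\gamma')\text{ matched}}
  \omega(\gamma)\omega(\gamma').
\end{equation}

The \emph{frame} of a matched pair is $(J,J',x,y)$, where $J=[\gamma]$,
$J'=[\gamma']$, and $x,y$ are the common origin and end of the paths. Let $P$
consist of $x$, $y$ and the vertices that have degree at least three in $J$ or
in $J'$. By \eqref{branch}, $|P|\leq4K+2\leq5K$. Let $\cA$ be the set of paths
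that are arcs of $(J,P\cap V(J))$ or of $(J',P\cap V(J'))$, a common arc being
counted once. By \eqref{arcs}, $|\cA|\leq12K$. The rank of $J\cup J'$ may be
large, but it plays no role. We first sum over the pairs with a given frame,
and then over the frames.

The path $\gamma$ is a concatenation of arcs of $J$, and $\gamma'$ is a
concatenation of arcs of $J'$. Every $\alpha\in\cA$ occurs at least twice in
these two lists taken together. Indeed, suppose that $\alpha$ is an arc of $J$
that occurs only once in $\gamma$. Since the pair is matched, all its edges
belong to $J'$. Its ends are in $P$ and its interior vertices are not, so it is
also an arc of $J'$, and it occurs in $\gamma'$. The same argument applies with
the roles exchanged.

Mark the first two occurrences of each arc. The lists of marked oriented arcs
in $\gamma$ and in $\gamma'$ can be chosen in at most $C(K)$ ways. They
separate $2|\cA|+2$ remaining pieces, possibly of length zero. Given the lists,
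each piece is a non-backtracking path with a known origin, in a known one of
the graphs $J,J'$. By Lemma \ref{inside} and \eqref{W2}, the sum of $\omega$
over the choices for one piece is at most
\[
  \sum_{t\geq0}16K(t+1)A\mathrm e^{-\beta t/2}\leq C(K,A,\beta).
\]
By submultiplicativity, the matched pairs with a given frame therefore
contribute to the sum in \eqref{pairs} at most
\begin{equation}\label{frame}
  C(K,A,\beta)\prod_{\alpha\in\cA}\omega(\alpha)^2.
\end{equation}

To sum \eqref{frame} over the frames, arrange the arcs of $J$ into an
exploration from $x$ as in Lemma \ref{rigid}. The skeleton of $J'$ is connected
and contains $x$, so we can append the other arcs of $\cA$ and obtain an
exploration $\alpha_1,\dots,\alpha_p$, with $p\leq12K$. Select $K/2$ rigid
arcs. The \emph{pattern} of the frame records the following data:
\begin{enumerate}[1)]
\item the number $p$, and which $\alpha_i$ are arcs of $J$ and of $J'$;
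\item for each $i$, which of $x$ and the earlier ends is the origin of
$\alpha_i$;
\item which of $x$ and the ends of the $\alpha_i$ is $y$;
\item the selected indices and their types (a) or (b), and for type (a), which
of $x$ and the earlier ends is the end of $\alpha_i$.
\end{enumerate}
There are at most $C(K)$ patterns. The frame is determined by its pattern, the
vertex $x$, and the paths $\alpha_1,\dots,\alpha_p$.

Fix a pattern, $x$, and $\alpha_1,\dots,\alpha_{i-1}$. The origin of $\alpha_i$
is then known, so the sum of $\omega(\alpha_i)^2$ over the possible $\alpha_i$
is at most $M$ by \eqref{W1}. If $i$ is selected, write
$\alpha_i=\alpha'\alpha''$ with $|\alpha''|=\ell$. Given $\alpha'$, there are
at most two choices for $\alpha''$ in case (a), by Lemma \ref{short}, and at
most one in case (b). Using \eqref{W1} for $\alpha'$ and \eqref{W2} for
$\alpha''$, the bound $M$ improves to $2A^2\mathrm e^{-2\beta\ell}M$. Summing
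successively over $\alpha_p,\dots,\alpha_1$, over $x$ and over the patterns, we
find
\[
  \sum_{\text{frames}}\ \prod_{\alpha\in\cA}\omega(\alpha)^2
  \leq C(K)\,N\,M^{12K}\big(2A^2\mathrm e^{-2\beta\ell}\big)^{K/2}.
\]
Combined with \eqref{gain}, \eqref{pairs} and \eqref{frame}, this proves the
proposition.
\end{proof}

\section{Proof of the theorems}\label{proofs}

\subsection{From eigenvectors to weighted paths}

Attach matrices $a_x=a_x^*$ in $M_D(\dC)$ to the vertices of $G_0$, and
matrices $a_e$ with $a_{\bar e}=a_e^*$ to its oriented edges. These
coefficients lift to every cover of $G_0$. On a finite cover $G$ with a
connection $u$, they define the Hermitian matrix
\[
  (H_uf)(x)=(a_x\otimes1)f(x)+\sum_{e:\,e^-=x}(a_e\otimes u_e)f(e^+).
\]
The same formula without the connection defines a self-adjoint operator $H$ on
$\ell^2(T;\dC^D)$. Let $\rho_H$ be the maximum of its spectrum. Both $\|H\|$
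and $\|H_u\|$ are at most $b:=1+\max_x\|a_x\|+\Delta\max_e\|a_e\|$. The
\emph{adjacency case} is $D=1$, $a_x=0$, $a_e=1$. In that case $\rho_H=\rho$,
and we allow $G$ to be any finite graph whose components have universal cover
$T$.

For $\Re z>\rho_H$, let $\Gamma=(z-H)^{-1}$. If $e$ is an oriented edge of $T$,
let $T_e$ be the component of $e^+$ once $e$ is removed. The compression of $H$
to $T_e$ has its spectrum in $[-b,\rho_H]$. Let $g_e=g_e(z)$ be the diagonal
block at $e^+$ of its resolvent, and put
\[
  w_e=a_eg_e.
\]
These matrices are holomorphic in $z$. They are invariant under the
automorphisms of $T$ that preserve the coefficients, so they are defined on the
edges of $G$. The Schur complement formula gives
\begin{equation}\label{schur}
  g_e^{-1}=z-a_{e^+}-\sum_{e':\,e\to e'}a_{e'}g_{e'}a_{e'}^*,\qquad
  \Gamma(x,x)^{-1}=z-a_x-\sum_{e:\,e^-=x}a_eg_ea_e^*.
\end{equation}
If $\gamma$ is the non-backtracking path from $x$ to $y$ in $T$, repeated use
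of the resolvent identity gives
\begin{equation}\label{product}
  \Gamma(x,y)=\Gamma(x,x)\,w(\gamma).
\end{equation}
The next lemma is a form of the Ihara--Bass correspondence; compare
\cite{An,BC}.

\begin{lemma}[Eigenvectors]\label{ihara}
If $z>\rho_H$ is an eigenvalue of $H_u$, then \eqref{fixed} has a nonzero
solution for the weights $w_e(z)$.
\end{lemma}

\begin{proof}
Let $H_uf=zf$ with $f\neq0$, and define
\[
  \psi(e)=(a_e\otimes u_e)f(e^+)-(a_eg_ea_e^*\otimes1)f(e^-).
\]
The eigenvalue equation at $e^+$ and the first identity in \eqref{schur} give
\[
  \sum_{e':\,e\to e'}\psi(e')
  =(g_e^{-1}\otimes1)f(e^+)-(a_e^*\otimes u_e^{-1})f(e^-).
\]
Multiplying by $a_eg_e\otimes u_e$ yields \eqref{fixed}. The second identity in
\eqref{schur} gives $\sum_{e^-=x}\psi(e)=(\Gamma(x,x)^{-1}\otimes1)f(x)$, so
$\psi\neq0$.
\end{proof}

For $0<\kappa\leq1$, let
$\Omega_\kappa=\{z\in\dC:\ \Re z\geq\rho_H+\kappa,\ |z|\leq b+1\}$.

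\begin{lemma}[Weights]\label{weights}
For all $z\in\Omega_\kappa$, the weights $w_e(z)$ satisfy \eqref{W1} with
$M=2D(2b+1)^4\kappa^{-4}$, and \eqref{W2} with constants $A,\beta$ that depend
only on $b$ and $\kappa$. In the adjacency case, $A$ and $\beta$ can be chosen
to depend only on $G_0$.
\end{lemma}

\begin{proof}
Non-backtracking paths in $G$ lift to $T$, so we may work on $T$. By the
spectral theorem, $\|\Gamma\|\leq\kappa^{-1}$ and
$(\Gamma+\Gamma^*)/2\geq\kappa(2b+1)^{-2}$. The second inequality implies
$\|\Gamma(x,x)^{-1}\|\leq(2b+1)^2\kappa^{-1}$. The first one shows that
$\sum_y\|\Gamma(x,y)\|^2$ and $\sum_y\|\Gamma(y,x)\|^2$ are at most
$D\kappa^{-2}$. With \eqref{product}, this proves \eqref{W1}.

Next, $\|H+b\|=\rho_H+b\leq2b$ and $|z+b|\geq\rho_H+b+\kappa$. In the series
$\Gamma=\sum_{i\geq0}(H+b)^i(z+b)^{-i-1}$, the terms with
$i<\operatorname{dist}(x,y)$ vanish at $(x,y)$. Therefore
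\[
  \|\Gamma(x,y)\|\leq\frac1\kappa
  \Big(\frac{2b}{2b+\kappa}\Big)^{\operatorname{dist}(x,y)},
\]
and \eqref{W2} follows from \eqref{product}.

Consider the adjacency case. Now $w_e(z)=\int(z-t)^{-1}\mu_e(dt)$ for a
probability measure $\mu_e$ on $[-\rho,\rho]$. For real $z>\rho$, the function
$w_e$ is positive and decreasing, and $w_e(z)<z$ by \eqref{schur}, since
$\Gamma(x,x)>0$. Hence the limit $w_e^\star=\lim_{z\downarrow\rho}w_e(z)$ lies
in $(0,\rho]$, and $|w_e(z)|\leq w_e^\star$ whenever $\Re z>\rho$. It is enough
to prove \eqref{W2} for the weights $w_e^\star$ on $G_0$.

For real $z>\rho$, consider the nonnegative matrix
$\big(w_e(z)^2\mathbf 1_{e\to e'}\big)$ indexed by the oriented edges of $G_0$.
By \eqref{W1} the sum of its powers converges. Letting $z\downarrow\rho$, we
see that $B=\big((w_e^\star)^2\mathbf 1_{e\to e'}\big)$ has spectral radius at
most one.

Every circuit $e_1\to\dots\to e_t\to e_1$ lies in the core of $G_0$, the graph
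left after repeatedly removing the leaves. The core is connected, has minimal
degree at least two, and is not a cycle. Its non-backtracking matrix is
therefore irreducible \cite{KS}, and some edge has at least two successors. If
$e_1,\dots,e_t$ are distinct, the transitions of the circuit are thus a proper
subset of the transitions of the core. The spectral radius of an irreducible
nonnegative matrix decreases strictly when a positive entry is deleted, so
$\prod_iw_{e_i}^\star<1$. There are finitely many such simple circuits, and
each has weight at most $\mathrm e^{-\beta t}$ for some common $\beta>0$.
Finally, by erasing circuits one at a time, the edges of any non-backtracking
path split into simple circuits and at most $2|E(G_0)|$ remaining edges. This
proves \eqref{W2}.
\end{proof}

\subsection{A single lift}

Suppose that $G$ has $N$ vertices and is $R$-tangle-free with
$R\geq\delta\log N$. Let $K$ be the integer attached in Section
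\ref{statistics} to $\delta$ and to the constant $\beta$ of Lemma
\ref{weights}. We claim that
\begin{equation}\label{onestep}
  \dP\big(H_u\text{ has an eigenvalue}\geq\rho_H+2\kappa\big)
  \leq Cs\,\kappa^{-48K-2}N^{-4},
\end{equation}
where $C$ depends only on $D,\Delta,b,A,\beta,\delta$.

By enlarging $C$, we may assume that $N$ is as large as Section
\ref{statistics} requires. Let $L(z)$ be the matrix \eqref{defL} for the
weights $w_e(z)$. By \eqref{tail}, it is continuous on $\Omega_\kappa$ and
holomorphic in the interior. If $z_0\geq\rho_H+2\kappa$ is an eigenvalue of
$H_u$, then $|z_0|\leq b$, and the disc of radius $\kappa$ around $z_0$ lies in
$\Omega_\kappa$. Lemmas \ref{ihara} and \ref{stopping} and the mean value
inequality give
\[
  \Delta^{-2}\leq\|L(z_0)\|_{\HS}^2
  \leq\frac1{\pi\kappa^2}\int_{\Omega_\kappa}\|L(z)\|_{\HS}^2\,d^2z.
\]
Now \eqref{onestep} follows from Markov's inequality, Proposition \ref{main}
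and Lemma \ref{weights}.

\begin{proof}[Proof of Theorem \ref{th:step}]
In the adjacency case $K$ and $C$ do not depend on $\kappa$. Take
$c=1/(48K+2)$ and $\kappa=N^{-c}/2$. Apply \eqref{onestep} to the centered
connections $u$ and $-u$, noting that $A_{-u}=-A_u$.
\end{proof}

\subsection{The tower}

\begin{proof}[Proof of Theorem \ref{th:tower}]
By Lemma \ref{tangles}, there is $\delta>0$ such that for large $n$, with
probability at least $1-N_0m^{-n/2}$, the graph $G_n$ is $R$-tangle-free with
$R\geq\delta\log N_n$. Given $G_n$, the next lift is described by a centered
connection of dimension $m-1$. So Theorem \ref{th:step} gives
\[
  \dP\big(\lambda_{n+1}\geq\rho+N_n^{-c}\big)\leq N_0m^{-n/2}+CmN_n^{-3}.
\]
The right side is summable. The Borel--Cantelli lemma proves \eqref{rate},
after $c$ is halved.

For the lower bound, fix a vertex $x_0$ of $G_0$ and a vertex $o$ of $T$ above
it, and let $x_n=(x_0,1,\dots,1)\in V(G_n)$. If $B(x_n,r)$ contains a cycle,
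then so does the support of some path of length $2r$ from $x_n$. By Lemma
\ref{tangles}, this has probability at most
$\Delta^{2r}\binom n{2r}m^{-(n-2r)}$, which is summable in $n$. Thus almost
surely, for each $r$ and all large $n$, the ball $B(x_n,r)$ is a copy of the
ball of radius $r$ around $o$ in $T$. Its preimage in $G_{n+1}$ then consists
of $m$ disjoint copies.

Given a finitely supported function $\xi\neq0$ on $T$, take $r$ large, and
place $\xi$ on one copy and $-\xi$ on another. The resulting function has sum
zero on each fiber. The adjacency operator multiplies its norm by the same
factor as it does for $\xi$ on $T$. Taking the supremum over $\xi$ gives
$\liminf_n\lambda_n\geq\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{seed}]
We may assume that $N_0$ is large. If $m^n\leq N_0^4$, then $G_n$ inherits the
radius $R\geq(\delta/5)\log N_n$ from $G_0$. By Lemma \ref{tangles}, with
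probability at least $1-C/N_0$, all the graphs $G_n$ with $m^n>N_0^4$ are
$\lfloor\delta_0n\rfloor$-tangle-free, and for these graphs
$\log N_n\leq\frac54n\log m$. So Theorem \ref{th:step} applies at every level,
with $T$ the $d$-regular tree and with constants that depend only on
$d,m,\delta$. It remains to sum \eqref{step} over $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:strong}]
Let $G_0$ be the bouquet of $k$ loops, and let $t_1,\dots,t_k$ be the
generators of $\dF_k$. Then $T$ is the Cayley graph of $\dF_k$. The test
functions used in the proof of Theorem \ref{th:tower}, now with values in
$\dC^D$, show that almost surely $\liminf_n\|\pi_n(p)\|\geq\|\reg(p)\|$ for
every $p$.

For the upper bound, first let
\begin{equation}\label{linear}
  p=c_0\otimes1+\sum_{i=1}^kc_i\otimes t_i,\qquad c_0,\dots,c_k\in M_D(\dC).
\end{equation}
The self-adjoint element
$\hat p=\left(\begin{smallmatrix}0&p\\p^*&0\end{smallmatrix}\right)$ defines
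coefficients in $M_{2D}(\dC)$ on $G_0$. For these coefficients
$H=\reg(\hat p)$, and $\pi_{n+1}(\hat p)$ is the matrix $H_u$ on $G_n$, where
$u$ is the connection of the next lift. The maxima of the two spectra are
$\|\reg(p)\|$ and $\|\pi_{n+1}(p)\|$. Apply \eqref{onestep} with a fixed
$\kappa$, together with Lemma \ref{tangles} and the Borel--Cantelli lemma, and
then let $\kappa\to0$ along a sequence. We obtain, almost surely,
\begin{equation}\label{limsup}
  \limsup_{n\to\infty}\|\pi_n(p)\|\leq\|\reg(p)\|.
\end{equation}
Both sides are Lipschitz in $(c_0,\dots,c_k)$. So almost surely \eqref{limsup}
holds for all $D$ and all $p$ of the form \eqref{linear}.

To reach all $p$ we use Pisier's linearization principle \cite{Pi}. It states
that if unitaries $U_1,\dots,U_k$ generate a $C^*$-algebra, then a unital
completely contractive map from the span of $1,U_1,\dots,U_k$ to a unital
$C^*$-algebra, which sends each $U_i$ to a unitary, extends to a
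$*$-homomorphism on the generated algebra. Take $U_i=\reg(t_i)$. For the target
take the algebra of bounded sequences of operators on the spaces of the
$\pi_n$, modulo the sequences that tend to zero. At every matrix level, its
norm is the upper limit of the norms. By \eqref{limsup}, the unital map
$U_i\mapsto(\pi_n(t_i))_n$ is completely contractive. Its extension is a
$*$-homomorphism, hence also completely contractive. This is \eqref{limsup} for
every $p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AV} M.~Ab\'ert and B.~Vir\'ag, Dimension and randomness in groups
acting on rooted trees, \emph{J. Amer. Math. Soc.} \textbf{18} (2005),
157--192.

\bibitem{ACKM} N.~Agarwal, K.~Chandrasekaran, A.~Kolla and V.~Madan, On the
expansion of group-based lifts, \emph{SIAM J. Discrete Math.} \textbf{33}
(2019), 1338--1373.

\bibitem{AL} A.~Amit and N.~Linial, Random graph coverings I: general theory
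and graph connectivity, \emph{Combinatorica} \textbf{22} (2002), 1--18.

\bibitem{An} N.~Anantharaman, Some relations between the spectra of simple and
non-backtracking random walks, arXiv:1703.03852.

\bibitem{BL} Y.~Bilu and N.~Linial, Lifts, discrepancy and nearly optimal
spectral gap, \emph{Combinatorica} \textbf{26} (2006), 495--519.

\bibitem{Bo} C.~Bordenave, A new proof of Friedman's second eigenvalue theorem
and its extension to random lifts, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}
\textbf{53} (2020), 1393--1439.

\bibitem{BCCT} C.~Bordenave, P.~Caputo, D.~Chafa\"{\i} and K.~Tikhomirov, On
the spectral radius of a random matrix: an upper bound without fourth moment,
\emph{Ann. Probab.} \textbf{46} (2018), 2268--2286.

\bibitem{BC} C.~Bordenave and B.~Collins, Eigenvalues of random lifts and
polynomials of random permutation matrices, \emph{Ann. of Math.} \textbf{190}
(2019), 811--875.

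\bibitem{CGTV} C.-F.~Chen, J.~Garza-Vargas, J.~A.~Tropp and R.~van Handel, A
new approach to strong convergence, arXiv:2405.16026.

\bibitem{ESY} L.~Erd\H{o}s, M.~Salmhofer and H.-T.~Yau, Quantum diffusion of
the random Schr\"odinger evolution in the scaling limit, \emph{Acta Math.}
\textbf{200} (2008), 211--277.

\bibitem{Fr03} J.~Friedman, Relative expanders or weakly relatively Ramanujan
graphs, \emph{Duke Math. J.} \textbf{118} (2003), 19--35.

\bibitem{Fr08} J.~Friedman, A proof of Alon's second eigenvalue conjecture and
related problems, \emph{Mem. Amer. Math. Soc.} \textbf{195} (2008), no.~910.

\bibitem{Gl} Y.~Glasner, Strong approximation in random towers of graphs,
\emph{Combinatorica} \textbf{34} (2014); arXiv:0905.0156.

\bibitem{HY} J.~Huang and H.-T.~Yau, Spectrum of random $d$-regular graphs up
to the edge, \emph{Comm. Pure Appl. Math.} \textbf{77} (2024), 1635--1723.

\bibitem{KS} M.~Kotani and T.~Sunada, Zeta functions of finite graphs,
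\emph{J. Math. Sci. Univ. Tokyo} \textbf{7} (2000), 7--25.

\bibitem{LPS} A.~Lubotzky, R.~Phillips and P.~Sarnak, Ramanujan graphs,
\emph{Combinatorica} \textbf{8} (1988), 261--277.

\bibitem{MSS} A.~W.~Marcus, D.~A.~Spielman and N.~Srivastava, Interlacing
families I: bipartite Ramanujan graphs of all degrees, \emph{Ann. of Math.}
\textbf{182} (2015), 307--325.

\bibitem{MOP} S.~Mohanty, R.~O'Donnell and P.~Paredes, Explicit near-Ramanujan
graphs of every degree, \emph{Proc. STOC} (2020), 510--523.

\bibitem{OW} R.~O'Donnell and X.~Wu, Explicit near-fully X-Ramanujan graphs,
\emph{Proc. FOCS} (2020); arXiv:2009.02595.

\bibitem{Pi} G.~Pisier, A simple proof of a theorem of Kirchberg and related
results on $C^*$-norms, \emph{J. Operator Theory} \textbf{35} (1996),
317--335.

\end{thebibliography}

\end{document}
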